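\documentclass[12pt]{article}
\usepackage{amsmath,amssymb}
\numberwithin{equation}{section}
\newcommand{\cR}{\mathcal R}
\newcommand{\fR}{\mathfrak R}
\newcommand{\R}{\mathbf R}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\newcommand{\dv}{\operatorname{div}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\rad}{\operatorname{rad}}
\newcommand{\qed}{\hspace*{\fill}$\Box$\medskip}
\newcommand{\head}[1]{\medskip\noindent{\bf #1}\ }
\newcommand{\pf}[1]{\medskip\noindent{\it #1}\ \ }

\begin{document}
\begin{center}
{\large\bf On the size of stable hypersurfaces\\
in manifolds of dimension up to eighteen}

\medskip
Claude. Autonomous unpublished manuscript
\end{center}

\noindent Table of Contents\\
1 Introduction\\
2 Conformal Weitzenb\"ock curvature\\
3 Stable hypersurfaces\\
4 Implications for complete hypersurfaces\\
5 Constructions

\section{Introduction}

In [ShY1] and [ShY2], Shen and Ye bounded the size of a stable minimal
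hypersurface $S^n$ in a manifold $M^m$, $m=n+1$, of uniformly positive
$\sigma$-weighted bi-Ricci curvature. Their weight has to lie between
$(n-1)/n$ and $4/(n-1)$, and this confines the theorem to $m\le6$.

The bound on the dimension has hardly moved since. Catino, Mastrolia and
Roncoroni [CMR] proved that complete two-sided minimal hypersurfaces of finite
index are compact if $m\le6$, the sectional curvature is nonnegative and the
Ricci curvature is uniformly positive. A parallel question of do Carmo [dC] asks
whether a complete noncompact stable hypersurface of constant mean curvature in
$\R^m$ must be minimal. It was answered for $m=4,5$ in [Ch], [ENR] and for $m=6$
in [CHL], [Mi]. Recently Z.~Wang [W] settled both problems in $S^7$ and $\R^7$,
using the stable Bernstein theorem of Hong, Li and Wang [HLW], whose analogue for
$m\ge8$ is false. The results known to us for $m\ge 8$ need further hypotheses on
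$S$, such as proper embeddedness [N].

In the present paper we reach dimension 18. First, we prove a size estimate for
$m\le17$. If $M$ has nonnegative curvature operator and $S$ is two-sided and
stable with constant mean curvature $H$, then
\[
\lambda_1(B_R)\le C/R^2
\]
for all relatively compact intrinsic balls of $S$, with an absolute constant $C$.
If also $Ric+H^2/n\ge\kappa>0$, then every point of $S$ lies within
$\sqrt{C/\kappa}$ of the boundary (Theorem 3). More generally, the estimate holds
for the weights
\[
1/4\le\sigma<4/(n-1)
\]
under a lower bound for an extension of bi-Ricci curvature from vectors to the
Clifford algebra (Theorem 2). We assume nothing about embeddedness, volume growth
or the size of the second fundamental form $A$.

As in [ShY2], the estimate comes from an intrinsic theorem of Bonnet-Myers type.
Ours concerns Dirac bundles with an eigensection of constant length. The Gauss
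equation costs $\frac{n-1}{n}|A|^2$ in the Ricci tensor, but only $\frac14|A|^2$
in the Weitzenb\"ock curvature of a suitable Dirac bundle. The main point is that
the threshold $4/(n-1)$ survives this change. Roughly speaking, the eigensection
provides a conserved flux, while the Weitzenb\"ock formula makes solutions of the
Dirac equation decay too fast to carry it.

Several ingredients have a history. Spinors were applied to stable minimal
hypersurfaces by Bei and Pipoli [BP] and by Stryker [St]. Ambient parallel spinors
serve as test sections in B\"ar [Ba]. The refined Kato inequality (see [CGH]) has
been combined with index theory to bound the bottom of the spectrum, see [WZ].
Lemma 4 adapts an estimate of Goette and Semmelmann [GS]. Weights made from
harmonic functions appear in [LW], [CCMMR], and potentials depending on a
distance function in [CZ].

Our second topic is complete hypersurfaces, for which the borderline dimension
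can be included. For $m\le18$, a closed manifold with nonnegative curvature
operator and positive Ricci curvature, for instance $S^m$, contains no complete
two-sided stable minimal hypersurface, and do Carmo's question has a positive
answer in $\R^m$ (Theorem 4 and its corollaries).

Our curvature hypothesis is stronger than that of Shen and Ye. The last topic
explains why some strengthening is necessary: for $m\ge7$ their estimate is false
for every weight (Theorem 5). We have not been able to decide whether our results
persist for $m\ge19$, or with sectional curvature in place of the curvature
operator. The constant $C$ is explicit but far from optimal.

\section{Conformal Weitzenb\"ock curvature}

Throughout this section $N$ is a connected Riemannian manifold of dimension
$n\ge6$, without boundary and not necessarily complete. A ball $B_R(p)$ is called
{\it interior} if its closure is compact. For an open set $\Omega$, we denote by
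$\lambda_1(\Omega)$ the infimum of $\int|\nabla\eta|^2/\int\eta^2$ over
$C_c^\infty(\Omega)$.

Let $E$ be a Dirac bundle over $N$, see [LM]. Thus $E$ is a Hermitian bundle with
a metric connection and a parallel Clifford multiplication by skew-Hermitian maps
$c(X)$, with $c(X)^2=-|X|^2$. We write $\la\ ,\ \ra$ for the {\it real part} of
the Hermitian product. The Dirac operator $D=\sum c(e_j)\nabla_{e_j}$ satisfies
\begin{equation}\label{weitz}
D^2=\nabla^*\nabla+\cR,\qquad \cR=\sum_{j<k}c(e_j)c(e_k)R^E(e_j,e_k).
\end{equation}
We assume that $E$ has a smooth section $\Phi$ with
\begin{equation}\label{unit}
|\Phi|\equiv1,\qquad D\Phi=\mu\Phi\quad\mbox{for a real constant }\mu.
\end{equation}

\head{Definition 1} The {\it conformal Weitzenb\"ock curvature} associated with a
smooth function $f>0$ and a weight $\sigma>0$ is the endomorphism
\[
\cR^{(f,\sigma)}=\cR-\mu^2-\sigma f^{-1}\Delta f.
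\]

For example, let $E$ be the bundle of complex differential forms and $\Phi=1$.
The restriction of $\cR^{(f,\sigma)}$ to 1-forms is then the conformal Ricci
tensor of [ShY2].

We shall use the standard inequalities
\begin{equation}\label{hardy}
\int(-w^{-1}\Delta w)\eta^2\le\int|\nabla\eta|^2,\qquad
\int|\nabla\ln w|^2\eta^2\le4\int|\nabla\eta|^2
\end{equation}
for compactly supported Lipschitz $\eta$. The first holds for every smooth $w>0$.
The second holds if $\Delta w\le0$, and follows from the first for $\sqrt w$.
By (\ref{weitz}) and (\ref{unit}),
\[
0=\tfrac12\Delta|\Phi|^2=|\nabla\Phi|^2+\la\cR\Phi,\Phi\ra-\mu^2,
\qquad|\nabla\Phi|^2\ge\mu^2/n.
\]
Hence the condition $\cR^{(f,\sigma)}\ge\kappa$ on an open set $\Omega$ implies
\begin{equation}\label{low}
-\sigma f^{-1}\Delta f\ge\kappa+\mu^2/n\ \mbox{ on }\Omega,\qquad
\sigma\lambda_1(\Omega)\ge\kappa+\mu^2/n.
\end{equation}

\head{Theorem 1} ({\it Bonnet-Myers theorem for Dirac bundles}) {\it Assume that
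$\cR^{(f,\sigma)}\ge\kappa$ for a weight $\sigma<4/(n-1)$ and a constant
$\kappa\ge0$. Then every interior ball satisfies
\[
\frac1\sigma\Big(\kappa+\frac{\mu^2}{n}\Big)\le\lambda_1(B_R(p))
\le\frac{C(n,\sigma)}{R^2}.
\]}

The next version admits the critical weight.

\head{Theorem $\mathbf{1'}$} {\it Let $N$ be complete and $\sigma\le4/(n-1)$.
Assume that $f$ is defined outside a compact set $N_0$ and that
$\cR^{(f,\sigma)}\ge\kappa$ there, where $\kappa\ge0$ and $\kappa+\mu^2>0$. Then
$N$ has finite volume.}

\medskip
We prepare the proofs by two lemmas. For a weight $0<s\le4/(n-1)$ and smooth
positive functions $f,u$, set
\[
a=\nabla\ln u,\qquad b=\nabla\ln f-\tfrac12a,
\]
\[
q=\frac{n-3}{n-1},\qquad\alpha=\frac1{n-1}-\frac s4\ge0,\qquad
\beta=s\Big(1-\frac{n-1}{n}s\Big)\ge\frac s3.
\]

\head{Lemma 1} {\it If $\Delta u\le0$, then every compactly supported smooth
section $\Psi$ satisfies
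\begin{multline*}
\int u^{-1}\Big\{\frac{n-1}{n}|D\Psi|^2
+\Big\la D\Psi,c\Big(\frac{2s}{n}b-qa\Big)\Psi\Big\ra\Big\}\\
\ge\int u^{-1}\Big\{\la\cR^{(f,s)}\Psi,\Psi\ra
+(\mu^2+\alpha|a|^2+\beta|b|^2)|\Psi|^2\Big\}.
\end{multline*}}

\pf{Proof} Let $2t=\frac{n+1}{n-1}-s>0$ and
\[
Z=s\nabla\ln f+ta,\qquad V=a+2Z=\frac{2n}{n-1}a+2sb.
\]
We apply (\ref{weitz}) to $\Psi$, integrate against $u^{-1}\Psi$, and subtract
$\int\dv(u^{-1}|\Psi|^2Z)=0$ from the right hand side. The result is
\begin{multline}\label{id}
\int u^{-1}\{|D\Psi|^2-\la D\Psi,c(a)\Psi\ra\}\\
=\int u^{-1}\{|\nabla\Psi|^2-\la\nabla_V\Psi,\Psi\ra+\la\cR\Psi,\Psi\ra
+(a\cdot Z-\dv Z)|\Psi|^2\}.
\end{multline}
Put $P_X=\nabla_X\Psi+\frac1nc(X)D\Psi$. Then $\sum c(e_j)P_{e_j}=0$ and
$|\nabla\Psi|^2=|P|^2+\frac1n|D\Psi|^2$. The first relation gives
$|P_{e_1}|^2\le(n-1)\sum_{j>1}|P_{e_j}|^2$ in any orthonormal base, whence
$|P_V|^2\le\frac{n-1}{n}|V|^2|P|^2$. Completing the square in $|P|$ we obtain
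\begin{equation}\label{kato}
|\nabla\Psi|^2-\la\nabla_V\Psi,\Psi\ra\ge\frac1n|D\Psi|^2
-\frac1n\la D\Psi,c(V)\Psi\ra-\frac{n-1}{4n}|V|^2|\Psi|^2.
\end{equation}
Since $\dv a\le-|a|^2$, we have
\[
a\cdot Z-\dv Z\ge-sf^{-1}\Delta f+\Big(\frac{n+1}{n-1}-\frac s4\Big)|a|^2
+2s\,a\cdot b+s|b|^2.
\]
Moreover,
\[
\frac{n-1}{4n}|V|^2=\frac{n}{n-1}|a|^2+2s\,a\cdot b+\frac{n-1}{n}s^2|b|^2,
\qquad\frac Vn-a=\frac{2s}{n}b-qa.
\]
Inserting these formulas and (\ref{kato}) into (\ref{id}) proves the lemma. \qed

By duality, Lemma 1 yields an inequality for functions. This is where $\Phi$ is
needed.

\head{Lemma 2} {\it Let $s<4/(n-1)$, and let $\cR^{(f,s)}\ge\kappa>0$ on an
interior ball $\Omega=B_r(p)$. Let $u$ be a smooth function on $\Omega$ which lies
between two positive constants and satisfies $\Delta u\le0$. For $\delta>0$ set
$\rho=\min\{\delta,r-\dist(p,\cdot)\}$. Then
\[
\kappa\int u\eta^2\le C_0\int u\Big(|\nabla\eta|+\frac{10|\eta|}{\rho}\Big)^2,
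\qquad C_0=n+34+\frac1{4\alpha},
\]
for all Lipschitz functions $\eta$ with compact support in $\Omega$.}

\pf{Proof} Set $y=10/\rho$, so that $|\nabla y|\le y^2/10$. Consider the operator
$D_y=D-\mu-iy$ and its formal adjoint $D_{-y}$. To a section $\Psi$ we associate
the vector field $J$ given by $J\cdot X=\la i\Psi,c(X)\Psi\ra$. It satisfies
\begin{equation}\label{J}
|J|\le|\Psi|^2,\qquad\dv J=2\la i\Psi,D\Psi\ra.
\end{equation}

{\it Step 1.} We claim that for $\Psi\in C_c^\infty(\Omega,E)$
\begin{equation}\label{apriori}
\kappa\int u^{-1}|\Psi|^2\le C_0\int u^{-1}|D_y\Psi|^2.
\end{equation}
Write $F=D_y\Psi$. Then
\begin{gather*}
|D\Psi|^2\le|F|^2+2(|\mu|+y)|F||\Psi|+(\mu^2+y^2)|\Psi|^2,\\
\la D\Psi,c(X)\Psi\ra=\la F,c(X)\Psi\ra+y\,J\cdot X.
\end{gather*}
From $\int\dv(u^{-1}yJ)=0$ and (\ref{J}) we get
\[
\int u^{-1}y\,J\cdot a=\int u^{-1}\{2y^2|\Psi|^2+2y\la i\Psi,F\ra+J\cdot\nabla y\}.
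\]
Lemma 1 therefore implies
\begin{equation}\label{Q}
\int u^{-1}(\kappa+Q)|\Psi|^2\le\int u^{-1}\Big\{|F|^2
+\Big(2|\mu|+|a|+\frac{2s}{n}|b|+4y\Big)|F||\Psi|\Big\},
\end{equation}
where
\[
Q=\frac{\mu^2}{n}+\alpha|a|^2+\beta|b|^2-\frac{2s}{n}y|b|
+\Big(2q-\frac{n-1}{n}-\frac1{10}\Big)y^2.
\]
As $n\ge6$, we have $2q-\frac{n-1}{n}\ge\frac{11}{30}$ and
$\frac{6s}{n^2}\le\frac2{15}$. Using
$\frac{2s}{n}y|b|\le\frac s6|b|^2+\frac{6s}{n^2}y^2$ we infer
\[
Q\ge\frac{\mu^2}{n}+\alpha|a|^2+\frac s6|b|^2+\frac{y^2}{8}.
\]
By Young's inequality, the four terms containing $|F||\Psi|$ in (\ref{Q}) add up
to at most $Q|\Psi|^2+(n+\frac1{4\alpha}+1+32)|F|^2$. This proves (\ref{apriori}).

{\it Step 2.} The image $D_y(C_c^\infty(\Omega,E))$ is dense in $L^2(\Omega,E)$.
Indeed, let $\Xi\in L^2$ be orthogonal to it. Then $D\Xi=(\mu-iy)\Xi$ weakly, so
$\Xi\in H^1_{loc}$, and the associated vector field has divergence $-2y|\Xi|^2$.
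Integration against $\chi^2$, where $\chi=(\rho-t)_+$ and $t>0$, gives
$\int y\chi^2|\Xi|^2\le\int\chi|\Xi|^2$. As $t\to0$ this becomes
$10\int\rho|\Xi|^2\le\int\rho|\Xi|^2$. Hence $\Xi=0$.

{\it Step 3.} Choose $\Psi_j\in C_c^\infty(\Omega,E)$ with
$D_y\Psi_j\to u\eta\Phi$ in $L^2$. By (\ref{apriori}),
\[
\int u\eta^2=\lim\int\la\Psi_j,D_{-y}(\eta\Phi)\ra
\le\Big(\frac{C_0}{\kappa}\int u\eta^2\Big)^{1/2}
\Big(\int u|D_{-y}(\eta\Phi)|^2\Big)^{1/2}.
\]
By (\ref{unit}), $D_{-y}(\eta\Phi)=c(\nabla\eta)\Phi+iy\eta\Phi$ has length at
most $|\nabla\eta|+y|\eta|$. \qed

\pf{Proof of Theorem 1} The lower bound is (\ref{low}). For the upper bound we
write $B_r=B_r(p)$, and we may assume $\lambda_1(B_R)>0$.

We first select a scale. The function $(r-R/2)^2\lambda_1(B_r)$ is bounded on
$[R/2,R]$. Fix an $r$ at which it is at least half its supremum, and set
$\Lambda=\lambda_1(B_r)$ and $\delta=(r-R/2)/4>0$. Comparison with the values at
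$r-2\delta$ and $R$ gives
\begin{equation}\label{scale}
\lambda_1(B_{r-2\delta})\le8\Lambda,\qquad R^2\lambda_1(B_R)\le128\,\delta^2\Lambda.
\end{equation}
It remains to bound $\delta^2\Lambda$.

Choose a smooth connected domain $G$ with $\overline{B_{r-\delta}}\subset G$ and
$\overline G\subset B_r$. Its boundary is nonempty, because $\Lambda>0$. Let
$\phi>0$ be its first Dirichlet eigenfunction, and put
\[
s=\frac12\Big(\sigma+\frac4{n-1}\Big),\qquad
\tilde f=f^{\sigma/s}\phi^{1-\sigma/s}.
\]
By the convexity of $|\cdot|^2$, we have
$-s\tilde f^{-1}\Delta\tilde f\ge-\sigma f^{-1}\Delta f+(s-\sigma)\Lambda$. Hence
$\cR^{(\tilde f,s)}\ge(s-\sigma)\Lambda$ on $G$.

By (\ref{scale}), some function in $C_c^\infty(B_{r-2\delta})$ has Rayleigh
quotient at most $9\Lambda$. Let $\chi\in C_c^\infty(B_{r-2\delta})$,
$0\le\chi\le1$, equal 1 on its support. Minimizing
$\int|\nabla u|^2/\int\chi u^2$ over $H_0^1(G)$ we obtain a smooth $u$ with
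\[
-\Delta u=\tau\chi u\ \mbox{ and }\ u>0\ \mbox{ in }G,\qquad u|_{\partial G}=0,
\qquad0<\tau\le9\Lambda.
\]
For $0<\varepsilon\le1/2$ set $v=u^{1+2\varepsilon}$ and
$I=\int_{B_{r-2\delta}}v$. We test the equation with $u^{2\varepsilon}$, and then
apply $\lambda_1(G)\ge\Lambda$ to $u^{1/2+\varepsilon}$. (In both steps, replace
$u^\gamma$ by $(u+t)^\gamma-t^\gamma$ and let $t\to0$.) This yields
\[
\int_Gv|\nabla\ln u|^2\le\frac{9\Lambda}{2\varepsilon}I,\qquad
\int_Gv\le\frac{9}{2\varepsilon}I.
\]

Now apply Lemma 2 on $B_{r-\delta}$ to $\tilde f$, $u$ and
$\eta=(\rho-t)_+u^\varepsilon$, and let $t\to0$. Note that $\rho=\delta$ on
$B_{r-2\delta}$. With $c_0=(s-\sigma)/C_0$ we obtain
\[
c_0\Lambda\delta^2I\le\int_Gv\,(11+\varepsilon\delta|\nabla\ln u|)^2
\le\Big(\frac{1089}{\varepsilon}+9\varepsilon\Lambda\delta^2\Big)I.
\]
The choice $\varepsilon=c_0/18$ gives $\delta^2\Lambda\le(198/c_0)^2$. By
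(\ref{scale}), the theorem holds with $C(n,\sigma)=128\,(198/c_0)^2$. \qed

\pf{Proof of Theorem $1'$} Suppose that $N$ has infinite volume. By (\ref{low}),
$\lambda_1(N\setminus N_0)>0$, so zero is not in the essential spectrum of
$\Delta$. It is not an eigenvalue either, since the constants are not in $L^2$.
Fix $\varphi\in C_c^\infty(N)$ with $\varphi\ge0$ and $\int\varphi=1$. There is
then a smooth positive $u\in H^1(N)$ with $-\Delta u=\varphi$.

For sections with compact support in $N\setminus N_0$, formulas (\ref{weitz}),
(\ref{hardy}) and the inequality $|\nabla|\Psi||\le|\nabla\Psi|$ give
\begin{equation}\label{gap}
\int|D\Psi|^2\ge(1-\sigma)\int|\nabla\Psi|^2+\mu^2\int|\Psi|^2.
\end{equation}
Since $\sigma<1$ and $\lambda_1(N\setminus N_0)>0$, the operator $D-\mu$ is
bounded below in $L^2$ on such sections. On a complete manifold, $D-\mu$ is
essentially self-adjoint, and such a bound outside a compact set makes it Fredholm
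[A]. Its $L^2$ kernel is thus finite dimensional, and does not contain $\Phi$.
Hence there is an $F\in C_c^\infty(N,E)$ orthogonal to this kernel with
$\int\la F,\Phi\ra=1$. Let $\Psi\in L^2$ be a solution of $(D-\mu)\Psi=F$. It is
smooth. We claim that
\begin{equation}\label{decay}
\int u^{-1}|\Psi|^2<\infty.
\end{equation}

Let $\chi$ be a smooth function which vanishes near $N_0\cup\operatorname{supp}F$
and equals 1 outside a compact set. Let $\chi_j$ be compactly supported cutoff
functions which equal 1 on an exhaustion of $N$ and satisfy
$|\nabla\chi_j|\le1/j$. Put
\[
\Psi_j=\chi_j\chi\Psi,\qquad F_j=(D-\mu)\Psi_j=c(\nabla(\chi_j\chi))\Psi.
\]
Lemma 1, with $s=\sigma$ and with $u+t$ in place of $u$, $t>0$, gives
\[
\Big(\kappa+\frac{\mu^2}{n}\Big)\int\frac{|\Psi_j|^2}{u+t}
\le\int\frac{|F_j|^2+(2|\mu|+|a|+|b|)|F_j||\Psi_j|}{u+t}.
\]
By (\ref{gap}), $\nabla\Psi_j$ is bounded in $L^2$. Since $f$ and $u+t$ are
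superharmonic, (\ref{hardy}) shows that $(|a|+|b|)|\Psi_j|$ is bounded in $L^2$ as
well. For fixed $t$, the contribution of $\nabla\chi_j$ to the right hand side
therefore tends to zero. The contribution of $\nabla\chi$ is an integral over a
fixed compact set, and is bounded independently of $t$. Letting $j\to\infty$ and
then $t\to0$ we obtain (\ref{decay}).

Finally, let $\eta=\min\{1,u/t\}\in H^1(N)$. For small $t$ it equals 1 on the
support of $F$, and
\[
\int u|\nabla\eta|^2\le\frac1t\int_{\{u<t\}}|\nabla u|^2
=\frac1t\int\varphi\min\{u,t\}\le1.
\]
Since $C_c^\infty(N)$ is dense in $H^1(N)$, we may integrate by parts to get
\[
1=\int\la(D-\mu)\Psi,\eta\Phi\ra=\int\la\Psi,c(\nabla\eta)\Phi\ra
\le\Big(\int_{\{u<t\}}u^{-1}|\Psi|^2\Big)^{1/2}.
\]
By (\ref{decay}), the right hand side tends to zero with $t$. This is a
contradiction. \qed

\section{Stable hypersurfaces}

Let $M$ be a Riemannian manifold of dimension $m=n+1$, not necessarily complete.
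We denote its connection by $\bar\nabla$, and its sectional, Ricci and scalar
curvatures by $K$, $Ric$ and $Sc$. Its curvature operator $\fR$ is normalized by
$\la\fR(v\wedge w),v\wedge w\ra=K(v,w)$ for orthonormal $v,w$.

Let $S$ be a connected, two-sided immersed hypersurface with unit normal $\nu$,
second fundamental form $AX=\bar\nabla_X\nu$ and constant mean curvature
$H=\operatorname{tr}A$. Boundary points are not counted as points of $S$, and
balls in $S$ are intrinsic. Let $\lambda(S)$ be the infimum of
$\int\eta L\eta/\int\eta^2$ over $C_c^\infty(S)$, where
\[
L=-\Delta-|A|^2-Ric(\nu)
\]
is the Jacobi operator. We call $S$ {\it stable} if $\lambda(S)\ge0$.

Let $E$ be the restriction to $S$ of the complexified Clifford algebra bundle of
$M$, with $v^2=-|v|^2$. For an orthonormal base $e_1,\dots,e_n,e_m=\nu$, the
monomials form a unitary base of $E$. We identify $e_j\wedge e_k$ with $e_je_k$
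for $j\ne k$. Left and right multiplications by vectors and by 2-vectors are
skew-Hermitian. For $X$ tangent to $S$ we set
\[
c(X)\Psi=X\nu\Psi,\qquad\nabla_X\Psi=\bar\nabla_X\Psi+\tfrac12c(AX)\Psi.
\]
No spin structure is involved. The curvature of $M$ will enter through the
Hermitian endomorphism
\[
W_\nu\Psi=\frac12\sum_{j<k\le n}
\big\{K(e_j,e_k)\Psi+e_je_k\,\Psi\,\fR(e_j\wedge e_k)\big\}.
\]
We recall that the symmetries of an algebraic curvature operator $\fR'$, on any
Euclidean space, imply the identity behind the Lichnerowicz formula:
\begin{equation}\label{bianchi}
\sum_{j<k}e_je_k\,\fR'(e_j\wedge e_k)=-\operatorname{tr}\fR'.
\end{equation}

\head{Lemma 3} {\it $E$ is a Dirac bundle over $S$. The section $\Phi=1$ satisfies
(\ref{unit}) with $\mu=-H/2$, and $\cR=W_\nu+\frac14(H^2-|A|^2)$. Consequently, if
$f>0$ and $Lf=\lambda f$, then
\[
\cR^{(f,\sigma)}=W_\nu+\sigma Ric(\nu)+\Big(\sigma-\frac14\Big)|A|^2+\sigma\lambda.
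\]}

\pf{Proof} The product $c(X)c(Y)$ is left multiplication by $XY$, and $\nabla$ is
a metric connection. In the trivialization given by a local frame
$e_1,\dots,e_n,\nu$ we have
\[
\bar\nabla\Psi=d\Psi+\theta\Psi-\Psi\theta,\qquad
\theta=\frac14\sum_{j,k\le m}\la\bar\nabla e_j,e_k\ra e_je_k.
\]
Let $\theta_S$ be the same sum over $j,k\le n$. Then
$\theta(X)=\theta_S(X)-\frac12(AX)\nu$, so that
\[
\nabla\Psi=d\Psi+\theta_S\Psi-\Psi\theta.
\]
Since $\theta_S$ is the spin connection form of $S$ and commutes with $\nu$, the
multiplication $c$ is parallel. The same formula gives
\[
R^E(X,Y)\Psi=-\tfrac12\fR_S(X\wedge Y)\Psi+\tfrac12\Psi\,\fR(X\wedge Y),
\]
where $\fR_S$ is the curvature operator of $S$. The expression for $\cR$ follows
from (\ref{weitz}), (\ref{bianchi}) and the Gauss equation
\[
\operatorname{tr}\fR_S=\sum_{j<k\le n}K(e_j,e_k)+\tfrac12(H^2-|A|^2).
\]
Finally, $\bar\nabla1=0$, whence $D1=\frac12\sum e_j(Ae_j)=-H/2$. \qed

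\head{Lemma 4} {\it Assume $\fR\ge0$ and set $T=Sc-2Ric(\nu)\ge0$. Then
\[
W_\nu+\tfrac14Ric(\nu)\ge\tfrac18\big(\sqrt{Sc}-\sqrt T\big)^2.
\]
In particular, the left hand side is nonnegative, and is positive where
$Ric(\nu)>0$.}

\pf{Proof} Write $\fR=\sum_l\omega_l\otimes\omega_l$ with real 2-vectors
$\omega_l$, and let $\omega_l'$ be the projection of $\omega_l$ to
$\Lambda^2\nu^\perp$. Then
\[
\la W_\nu\Psi,\Psi\ra=\frac T4|\Psi|^2
-\frac12\sum_l\la\Psi\omega_l,\omega_l'\Psi\ra.
\]
Applying (\ref{bianchi}) to the curvature tensor of $M$ and to its restriction to
$\nu^\perp$, we get $\sum\omega_l^2=-Sc/2$ and $\sum(\omega_l')^2=-T/2$. Hence
\[
\sum|\Psi\omega_l|^2=\frac{Sc}{2}|\Psi|^2,\qquad
\sum|\omega_l'\Psi|^2=\frac T2|\Psi|^2.
\]
By the Cauchy-Schwarz inequality, $W_\nu\ge\frac14(T-\sqrt{T\,Sc})$. It remains to
add $\frac14Ric(\nu)=\frac18(Sc-T)$. \qed

\head{Definition 2} The {\it $\sigma$-weighted Clifford bi-Ricci curvature}
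$C_\sigma Rc(\nu)$ in the direction of a unit vector $\nu$ is the least eigenvalue
of $W_\nu+\sigma Ric(\nu)$.

\medskip
To explain the name, let $v\perp\nu$ be a unit vector, regarded as an element of
the Clifford algebra. Taking $e_1=v$ one finds
\[
\la(W_\nu+\sigma Ric(\nu))v,v\ra=Ric(v)+\sigma Ric(\nu)-K(v,\nu).
\]
This is the weighted bi-Ricci curvature $B_\sigma Rc(v,\nu)$ of [ShY2]. Thus
$C_\sigma Rc(\nu)\le B_\sigma Rc(v,\nu)$.

\head{Definition 3} Let $\rad(S)$ be the supremum of the radii of the interior
balls of $S$.

\medskip
If $S$ is the interior of a complete manifold with nonempty boundary, then
$\rad(S)=\sup\dist(\cdot,\partial S)$, the quantity called
$\operatorname{diam}(S,\partial S)$ in [ShY2]. If $S$ is complete, then
$\rad(S)=\infty$.

\head{Theorem 2} {\it Let $7\le m\le17$ and $1/4\le\sigma<4/(n-1)$. Assume that
$C_\sigma Rc(\nu)\ge\kappa$ along $S$, for a constant $\kappa$ with
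$\kappa+\sigma\lambda(S)\ge0$. Then every interior ball of $S$ satisfies
$\lambda_1(B_R(p))\le C(n,\sigma)/R^2$. Moreover,
\[
\rad(S)\le\sqrt{\frac{\sigma\,C(n,\sigma)}{\kappa+\sigma\lambda(S)+\sigma H^2/n}}
\]
whenever the denominator is positive.}

\pf{Proof} Let $N$ be a smooth, connected, relatively compact domain of $S$ which
contains the closure of $B_R(p)$. Let $f>0$ be a first eigenfunction of $L$ on
$N$, with the Dirichlet condition if $\partial N\ne\emptyset$. Its eigenvalue is
at least $\lambda(S)$. Lemma 3 and $|A|^2\ge H^2/n$ give
\[
\cR^{(f,\sigma)}\ge\kappa+\sigma\lambda(S)+\Big(\sigma-\frac14\Big)\frac{H^2}{n}\ge0.
\]
Since $\mu^2=H^2/4$, both assertions follow from Theorem 1. \qed

\head{Theorem 3} {\it There is an absolute constant $C$ with the following
property. Let $M$ have nonnegative curvature operator and dimension $3\le m\le17$,
and let $S$ be stable. Then every interior ball of $S$ satisfies
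\[
\lambda_1(B_R(p))\le C/R^2.
\]
If in addition $Ric(\nu)+H^2/n\ge\kappa>0$ along $S$, then
\[
\rad(S)\le\sqrt{C/\kappa}.
\]}

\pf{Proof} For $6\le n\le16$ we have $1/4<4/(n-1)$, and $C_{1/4}Rc\ge0$ by
Lemma 4. Theorem 2 then gives the first assertion. For $n<6$ we apply this to
$S\times\R^{6-n}\subset M\times\R^{6-n}$, which is stable by Fubini's theorem. The
ball $B_R((p,0))$ is interior and lies in $B_R(p)\times\R^{6-n}$, so its first
eigenvalue is at least $\lambda_1(B_R(p))$. The second assertion follows because
stability implies $\lambda_1(B_R(p))\ge\kappa$. \qed

\section{Implications for complete hypersurfaces}

We keep the assumption that $S$ is connected, two-sided and of constant mean
curvature. Recall from [FC] that if $S$ is complete and $L$ has finite index, then
$S$ is stable outside a compact set, and $Lf=0$ has a positive solution there.

\head{Theorem 4} {\it Let $M$ have nonnegative curvature operator, and let $S$ be
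complete and of finite index, with $Ric(\nu)+H^2/n\ge\kappa>0$. Assume that either
\\
(1) $3\le m\le17$, or\\
(2) $m=18$ and $M$ is closed, or Euclidean, or the product of a closed manifold
and a Euclidean space.\\
Then $S$ is compact.}

\pf{Proof} Suppose that $S$ is noncompact. Then it contains stable interior balls
of arbitrarily large radius. In case (1) this contradicts Theorem 3.

In case (2) we have $4/(n-1)=1/4$. Let $f>0$ solve $Lf=0$ outside a compact set.
By Lemmas 3 and 4,
\[
\cR^{(f,1/4)}\ge\tfrac18\big(\sqrt{Sc}-\sqrt{Sc-2Ric(\nu)}\big)^2\ge0.
\]
If $H\ne0$, then $\mu\ne0$. If $H=0$, then the middle expression has a positive
lower bound, because $Ric(\nu)\ge\kappa$ and $Sc$ is bounded. In both cases
Theorem $1'$ shows that $S$ has finite volume. But a complete noncompact
hypersurface of bounded mean curvature in a manifold of bounded geometry has
infinite volume [Fr]. \qed

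A closed hypersurface with $Ric(\nu)>0$ is unstable, as the constant test function
shows. Hence we have

\head{Corollary 1} {\it A closed manifold of dimension $3\le m\le18$ with
nonnegative curvature operator and positive Ricci curvature admits no complete,
two-sided, immersed stable minimal hypersurface. This applies to the round spheres
and to all symmetric spaces of compact type in these dimensions.}

\medskip
One calls $S$ {\it weakly stable} if $\int\eta L\eta\ge0$ for all
$\eta\in C_c^\infty(S)$ with $\int\eta=0$. The index of $L$ is then at most one.
The closed weakly stable hypersurfaces of $\R^m$ and $S^m$ are geodesic spheres
[BC], [BCE]. We obtain the following answer to do Carmo's question.

\head{Corollary 2} {\it Let $3\le m\le18$. A complete, noncompact, two-sided
hypersurface of constant mean curvature and finite index immersed in $\R^m$ is
minimal. A complete, two-sided, weakly stable hypersurface of constant mean
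curvature $H$ immersed in $S^m$, or in $\R^m$ with $H\ne0$, is a geodesic sphere.}

\section{Constructions}

We show here that bi-Ricci curvature alone gives no size estimate beyond dimension
six. For the weight $\sigma=1$ and $m\ge6$, counterexamples are due to Xu [X], and
we use his device of a very small spherical factor. The manifolds below are not
complete. This is permitted in [ShY2, Theorem 2], since the hypersurfaces have
compact closure.

\head{Theorem 5} {\it Let $m\ge4$, and let $0<\sigma<\frac{m-2}{m-1}$ or
$\sigma>\frac4{m-2}$. (For $m\ge7$ this covers every $\sigma>0$.) Then there are
$m$-dimensional manifolds with $B_\sigma Rc\ge1$ which contain two-sided stable
minimal hypersurfaces $S$ with compact closure and arbitrarily large $\rad(S)$.}

\pf{Proof} Set $k=m-2$. Near $\{z=0\}$ in $\R^2\times S^k$ consider the metric
\[
dz^2+x(z)^2dt^2+\varepsilon^2w(z,t)^2g_{S^k},
\]
and let $S=\{z=0,\ |t|<\ell\}$. We shall choose $x$ and $w$ so that, along $z=0$,
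the base has constant Gauss curvature $K_0$ and the Hessian of $w$ is $q_0w$ times
the base metric. There we have, for orthonormal $v_1,v_2$ tangent to the base,
\[
Ric(\nu)=K_0-kq_0,\qquad
B_\sigma Rc(v_1,v_2)=\kappa_0:=\sigma K_0-k(1+\sigma)q_0.
\]

If $\sigma<k/(k+1)$, take
\[
x=1-kz+\tfrac12k(2k+1)z^2,\qquad w=1+z-\tfrac12kz^2.
\]
Then $K_0=-k(2k+1)$, $q_0=-k$ and $\kappa_0=k^2-\sigma k(k+1)>0$. The principal
curvatures of $S$ are $-k,1,\dots,1$, and $Ric(\nu)=-k(k+1)=-|A|^2$. So $S$ is
minimal and $L=-\Delta$.

If $\sigma>4/k$, take
\[
x=1-\tfrac12\big(k+\tfrac14k^2\big)z^2,\qquad w=e^t\big(1+\tfrac12z^2\big).
\]
Then $K_0=k+k^2/4$, $q_0=1$ and $\kappa_0=\sigma k^2/4-k>0$. Now $S$ is totally
geodesic, $Ric(\nu)=k^2/4$, and $f=e^{-kt/2}$ solves $Lf=0$.

In both cases $S$ is stable and $\rad(S)\ge\ell$. Let $v_1,v_2$ be any orthonormal
pair, with components $v_1',v_2'$ tangent to $S^k$. In an orthonormal frame
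adapted to the product, $B_\sigma Rc(v_1,v_2)$ is the sum of a term independent of
$\varepsilon$ and of $(\varepsilon w)^{-2}$ times
\[
(k-1)(|v_1'|^2+\sigma|v_2'|^2)-|v_1'\wedge v_2'|^2
\ \ge\ |v_1'|^2(1-|v_2'|^2)+\sigma|v_2'|^2.
\]
This is positive unless $v_1'=v_2'=0$. By compactness, for small $\varepsilon$ we
have $B_\sigma Rc>\kappa_0/2$ on $\overline S$, and hence on a neighborhood $M$ of
$\overline S$. As $\kappa_0$ does not depend on $\ell$, a rescaling finishes the
proof. \qed

\head{Remark 1} The range of weights in Theorem 1 is optimal. Indeed, let $N$ be
the hypersurface of the second example, so that $n=k+1$, and let $E$ be the bundle
of forms. The curvature operator of $N$ is diagonal. The planes containing
$\partial_t$ have curvature $-1$, and those tangent to $S^k$ have nonnegative
curvature if $\varepsilon e^\ell\le1$. Hence $\cR\ge-k$, and
$\cR^{(f,\sigma)}\ge0$ for every $\sigma\ge4/(n-1)$. But
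$\lambda_1(N)\ge k^2/4$, however large $\ell$ is.

\head{Remark 2} For every Dirac bundle over $S$, the mean of the eigenvalues of
$\cR$ is one quarter of the scalar curvature of $S$. For a minimal hypersurface of
$\R^m$ this equals $-\frac14|A|^2$. So no other choice of bundle improves the
constant $1/4$ in Lemma 3. In view of Remark 1, the dimensions $m\ge19$ call for
an additional idea.

\end{document}
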